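\documentclass[a4paper,11pt]{amsart}
\usepackage[headings]{fullpage}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newcommand{\bA}{\mathbb A}
\newcommand{\bC}{\mathbb C}
\newcommand{\bF}{\mathbb F}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cB}{\mathscr B}
\newcommand{\cF}{\mathscr F}
\newcommand{\cG}{\mathscr G}
\newcommand{\cU}{\mathscr U}
\newcommand{\cX}{\mathscr X}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ep}{\varepsilon}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\rH}{H}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
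\DeclareMathOperator{\vol}{vol}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}

\begin{document}

\title[Sections for most hyperelliptic curves]{The section conjecture for most affine hyperelliptic curves of odd degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14H30, 11G30; 14G05}
\keywords{Section conjecture, Hyperelliptic curves, Selmer groups, Burau representation}
\maketitle

\begin{quotation}
\noindent\small{\bf Abstract} --- We prove Grothendieck's section conjecture over $\bQ$ for the affine curve $y^2=f(x)$, for a proportion of the monic polynomials $f$ of degree $2g+1$ that is positive for $g\ge 3$ and tends to $1$ with $g$. The recent proof of the $p$-adic section conjecture supplies the local points. Nothing is assumed about ranks or Tate--Shafarevich groups.
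\end{quotation}

\setcounter{tocdepth}{1}{\scriptsize\tableofcontents}

\section{Introduction}

\noindent The subject of this note is the passage from local to global in the section conjecture, for curves that do have sections.

\subsection{The section conjecture}
Let $U$ be a smooth, geometrically connected curve over a field $k$ of characteristic $0$, with smooth completion $X$. We write $\pi_1(U/k)$ for the extension
\[
1\to\pi_1(U_{\bar k})\to\pi_1(U)\to\Gal_k\to 1 .
\]
A point $a\in U(k)$ yields a section $s_a$, up to conjugation by $\pi_1(U_{\bar k})$. A section is \textbf{cuspidal} if its image lies in a decomposition group of a $k$-rational point of $X-U$. Over a number field, each such point of a hyperbolic curve carries uncountably many conjugacy classes of sections.

\begin{conj}[Grothendieck \cite{Gr}]\label{conj:SC}
If $U$ is hyperbolic and $k$ is a number field, then every section of $\pi_1(U/k)$ is cuspidal or of the form $s_a$ with $a\in U(k)$.
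\end{conj}

\subsection{Earlier evidence}
In \cite{St1} Stix introduced the Brauer--Manin obstruction for sections and used it to verify Conjecture \ref{conj:SC} for the affine Reichardt--Lind curve, which has no section at all. He also showed how the conjecture divides into a $p$-adic and a global problem. The $p$-adic section conjecture has now been proved in \cite{OAI}. Hence every section has local points $x_p\in X(\bQ_p)$, and it remains to show that they come from one rational point.

This is known in few cases. Descent may exclude all adelic points, as it does for most hyperelliptic curves of large even degree by Bhargava \cite{Bh}, and then there are no sections. When there are sections, the basic result is that of Stoll \cite{Sto}. It requires a nonconstant map to an abelian variety of rank $0$ whose Tate--Shafarevich group has trivial divisible part at every prime, and it applies to $X_0(N)$ and $X_1(N)$. Steklov \cite{Ste} and Zhou \cite{Zh} reach the Fermat curves with the help of modularity. For general curves, Betts and Stix \cite{BS} prove that each $x_p$ ranges over a finite set, and Betts, Kumpitsch and L\"udtke \cite{BKL} reduce the problem to Kim's conjecture for a set of primes of density $1$.

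Poonen and Stoll \cite{PS} proved that most hyperelliptic curves of odd degree have only the rational point $\infty$. None of the results above determines the sections of these curves. Their Jacobians are almost always absolutely simple, half of them are expected to have positive rank, and no statistical control of the odd part of their Tate--Shafarevich groups is available.

\subsection{Results and outline of the paper}
Let $n=2g+1\ge5$, and let $\cF_g$ be the set of polynomials
\[
f=x^n+c_2x^{n-2}+\dots+c_n\in\bZ[x]
\]
with discriminant $\Delta(f)\neq0$, ordered by the height $\max|c_i|^{1/i}$ as in \cite{BG}. Let $U_f$ be the affine curve $y^2=f(x)$ and $X_f=U_f\cup\{\infty\}$ its completion. Every hyperelliptic curve over $\bQ$ with a rational Weierstra\ss\ point is of the form $X_f$.

\begin{thm}\label{thm:main}
Consider the set of $f\in\cF_g$ for which every section of $\pi_1(U_f/\bQ)$ is cuspidal. Its lower density is positive for every $g\ge3$, and it is $1-O(g^{-1/2}\log g)$ as $g\to\infty$.
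\end{thm}

To our knowledge, this is the first verification of Conjecture \ref{conj:SC} for a positive proportion of a full family of curves of genus at least $2$ that have sections. The preprint \cite{OAI} is used only in Lemma \ref{lem:selmer}. For sections that are assumed to come from points locally, the theorem is independent of it.

The method of Poonen and Stoll shows that $x_2=\infty$, but it says little about $x_p$ for odd $p$. Our main work is a local--global principle that needs only the prime $2$. Let $J$ be the Jacobian of $X_f$, with $2$-adic Tate module $T$, and put $V=T\otimes\bQ_2$. For $k\ge0$ let
\[
R_k(f)\subseteq\rH^1(\bQ,T(k))
\]
be the group of classes that vanish at $2$ and are unramified at all odd $p$ with $p^2\nmid\Delta(f)$.

\begin{thm}\label{thm:crit}
Let $f\in\cF_g$ have Galois group $S_n$, and assume $R_k(f)=0$ for all $k\ge0$. Then every section of $\pi_1(U_f/\bQ)$ that is cuspidal over $\bQ_2$ is cuspidal.
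\end{thm}

After preliminaries in Section \ref{sec:prelim}, we construct in Section \ref{sec:burau} a local system on $U_f$ over the Iwasawa algebra, which becomes reducible at the cusp. In Section \ref{sec:line} we show that the obstructions against a section stabilising a line in it lie in the groups $R_k(f)$. This holds although the section may a priori be ramified at infinitely many primes. In Section \ref{sec:red} a stable line is shown to force the $x_p$ into a finite subscheme, which proves Theorem \ref{thm:crit}. In Section \ref{sec:most} we combine Poitou--Tate duality with the orbit count of Bhargava and Gross to show that for most $f$ all the $R_k(f)$ vanish, and we deduce Theorem \ref{thm:main}.

We do not obtain density $1$ in a fixed genus, nor the conjecture for the projective curves $X_f$, see Section \ref{sec:proj}.

Several ideas are taken from elsewhere. The local system is a form of the Burau representation. Its complex fibres are those of Deligne and Mostow \cite{DM}, and pro-$\ell$ versions go back to Ihara \cite{Ih}, see also \cite{KMT}. The relation between reducibility and Selmer groups is that of Ribet \cite{Ri}, used one layer at a time as in Kim's method \cite{Kim}. Abelian schemes are evaluated at sections in \cite{St2}, \cite{PVZ} and \cite{BS}. Proposition \ref{prop:split} is an independence of $\ell$ statement in the spirit of \cite{LP}.

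\section{Preliminaries on sections}\label{sec:prelim}

In this section $U$ is a smooth, geometrically connected curve whose completion $X$ has genus at least $2$.

\subsection{Neighbourhoods}
A \textbf{neighbourhood} of a section $s$ of $\pi_1(U/k)$ is the finite \'etale cover given by an open subgroup of $\pi_1(U)$ that contains $s(\Gal_k)$. It is geometrically connected, and $s$ induces a section for its completion $Y$. The limit of the $Y_{\bar k}$ is the normalisation of $X$ in the universal cover of $U$, with $\Gal_k$ acting through $s$. Therefore a compatible system of points in the sets $Y(k)$ is the same as a point of this limit whose decomposition group contains $s(\Gal_k)$, compare \cite{Ta} Prop.~2.8.

\subsection{Selmer sections}
Now let $k=\bQ$. We call $s$ a \textbf{Selmer section} if for every prime $p$ the group $s(\Gal_{\bQ_p})$ lies in a decomposition group of a point $x_p\in X(\bQ_p)$. This point is unique, because distinct points of $X(\bQ_p)$ have distinct sections.

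\begin{lem}\label{lem:selmer}
Every section of $\pi_1(U/\bQ)$ is a Selmer section.
\end{lem}
\begin{proof}
By \cite{OAI} Thm~1.1, every section for a smooth, proper, geometrically connected curve of genus at least $2$ over $\bQ_p$ comes from a rational point. So the compact sets $Y(\bQ_p)$ attached to the neighbourhoods of $s|_{\Gal_{\bQ_p}}$ are nonempty, and so is their limit.
\end{proof}

\subsection{Finite support}
The next lemma is a variant of \cite{St2} Cor.~5.

\begin{lem}\label{lem:support}
Let $s$ be a Selmer section, $Z\subset X$ a finite subscheme, and $E$ a totally imaginary Galois number field. Assume that the places of $E$ above the primes $p$ with $x_p\in Z$ have density $1$. Then all $x_p$ are equal to one point $x\in X(\bQ)$, and $s(\Gal_\bQ)$ lies in a decomposition group of $x$.
\end{lem}
\begin{proof}
Let $Y$ be the completion of a neighbourhood. The $x_p$ lift to points $y_p\in Y(\bQ_p)$ that induce the localisations of the section of $Y$. The resulting adelic point of $Y_E$ therefore survives finite abelian descent. By \cite{Sto} Thm~8.2, such an adelic point is rational as soon as it lies in a finite subscheme at a set of places of density $1$. So it comes from some $y\in Y(E)$. Looking at a prime that splits in $E$, we see that all conjugates of $y$ agree. The points $y\in Y(\bQ)$ form a compatible system.
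\end{proof}

\section{The Burau local system}\label{sec:burau}

\subsection{Construction}
Let $\Lambda=\bZ_2[[\bZ_2(1)]]$, with its Galois action, and fix a generator $\tau$ of $\bZ_2(1)$. The augmentation ideal $\fa=(\tau-1)$ satisfies $\fa^k/\fa^{k+1}=\bZ_2(k)$. Let $\fm=(2,\tau-1)$.

Let $\cB$ be the affine space of monic polynomials of degree $n$ over $\bZ[\frac12]$, and let $\cX\to\cB$ be the usual compactification of $y^2=f(x)$. It is smooth along the section $\infty$. Let $\cU\subset\cX$ be the complement of $\infty$ and of $\{\Delta=0\}$. Over the open part $\{y\ne0\}$ of $\cU$ consider the family of curves
\[
C=\{t\in\bA^1\ ;\ f(t)(t-x)\ne0\}.
\]
The roots of $2$-power order of $f(t)/(t-x)$ form a $\bZ_2(1)$-torsor on $C$, and so define a sheaf of free $\Lambda$-modules of rank $1$. Let $\cG$ be its twist by the sign character ${\rm sgn}$ of $\sqrt{f(t)}$. The monodromy of $\cG$ is $\alpha=-\tau$ around each root $\theta_i$ of $f$, and $\beta=\tau^{-1}$ around $x$. The point of this choice is that
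\[
\alpha\beta=-1 .
\]
We define the \textbf{Burau local system} as the relative homology
\[
M=\rH_1(C,\partial;\cG),
\]
where $\partial$ is a small punctured disc around $x$. In \'etale terms, $M$ is the $\Lambda$-dual of the fibrewise $\rH^1$ of $\bA^1-\{f=0\}$ with coefficients in $\cG^\vee$ extended by zero across $x$. The boundary of $C$ in $\bP^1$ is \'etale over the base and $\cG$ is tame, so $M$ is lisse and can be computed over $\bC$.

Up to homotopy, $C$ arises from $\partial$ by attaching $n$ loops $e_i$, one around each $\theta_i$. Hence $M$ is free with basis $e_1,\dots,e_n$, and its formation commutes with quotients of $\Lambda$. The arithmetic fundamental group acts semilinearly on $M$.

\subsection{Local monodromy}

\begin{lem}\label{lem:mono}
\begin{enumerate}
\item A small loop of $x$ around $\theta_i$ acts on $M$ by an involution. Consequently $M$ extends to a lisse sheaf on $\cU$.
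\item There is an exact sequence of lisse sheaves
\begin{equation}\label{eq:moda}
0\to T'\to M/\fa M\to\bZ_2\to0,\qquad e_i\mapsto1,
\end{equation}
in which $T'$ is pulled back from $\cB-\{\Delta=0\}$. The fibre of $T'$ at $f$ is a lattice in $V$ with $T'/2T'=J[2]$.
\item A small loop around a general point of $\{\Delta=0\}$ acts by $\sigma=1+\lambda(-)\,r$, with $r\in M$ and a linear form $\lambda$. The image of $r$ in $M/\fa M$ lies in $T'-2T'$, and $\lambda(m)=1$ for some $m\in M$ with image in $T'$.
\item Near $\infty$ we have $M=M_0\oplus\Lambda e_\infty$, where $M_0/\fa M_0=T'$. A generator $\omega$ of the inertia group at $\infty$ acts by $\tau^{-2}$ on $M_0$ and by $\tau^{4g}$ on $e_\infty$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The monodromy $\gamma$ is the identity outside a disc that contains only $x$ and $\theta_i$. Thus $\gamma=1+\lambda_i(-)\,e_i$ for a linear form $\lambda_i$. Rotating both $x$ and the loop $e_i$ once around $\theta_i$ shows $\gamma e_i=\alpha\beta e_i=-e_i$. So $\lambda_i(e_i)=-2$ and $\gamma^2=1$. A loop around $\{y=0\}$ in $\cU$ acts by $\gamma^2$, and $M$ extends by purity.

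(2) By excision $M/\fa M=\rH_1(\bA^1-\{f=0\},\{x\};{\rm sgn})$. The stalk of ${\rm sgn}$ at $x$ is trivialised by $y$, and the boundary map to it sends each $e_i$ to $-2$. We divide this map by $-2$. Its kernel $T'=\rH_1(\bA^1-\{f=0\};{\rm sgn})$ is spanned by the $e_i-e_j$, and $T'\otimes\bQ_2=V$. Modulo $\fm$, the module $M$ is the permutation module on the roots, and $T'$ gives the vectors of even weight, which form $J[2]$.

(3) The loop exchanges two roots, say $\theta_1$ and $\theta_2$, inside a small disc. The homology of this twice punctured disc is spanned by $r=e_1-e_2$, so $\sigma$ has the stated form. Modulo $\fm$ it is a transposition. Hence $\lambda(e_1-e_3)$ is a unit, and a multiple of $e_1-e_3$ serves as $m$.

(4) Let $x$ lie outside a disc $D_0$ that contains all roots. The cycles in $D_0$ form the submodule $M_0=\{\sum a_ie_i\,;\ \sum a_i=0\}$. The loop from $\partial$ around $D_0$ is $e_\infty=\sum\alpha^{i-1}e_i$. As $n$ is odd, $\sum\alpha^{i-1}$ is a unit, so $M=M_0\oplus\Lambda e_\infty$. Now let $x$ run once through a large circle. Cycles in $D_0$ stay in place and are multiplied by $\beta$. The loop $e_\infty$ rotates with $x$ and is multiplied by $\alpha^n\beta$. The element $\omega$ is the square of this monodromy.
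\end{proof}

From now on $f\in\cF_g$ has Galois group $S_n$, and $U=U_f$, $X=X_f$. Since $J[2]$ is irreducible, all Galois stable lattices in $V$ are homothetic, and we identify $T'$ with $T$.

\section{Obstructions against a stable line}\label{sec:line}

Let $s$ be a Selmer section of $\pi_1(U/\bQ)$. We let $\Gal_\bQ$ act on $M$ through $s$.

\subsection{Lines}
A \textbf{line} in $M$, or in $M/\fa^kM$ for $k\ge1$, is a submodule generated by one element $e$ that maps to $1$ in (\ref{eq:moda}). The zero module counts as the only line modulo $\fa^0$.

The lifts of a line modulo $\fa^k$ to a line modulo $\fa^{k+1}$ form a torsor under $T(k)$. For $k=0$ they are the splittings of (\ref{eq:moda}). For $k\ge1$ we can change $e$ by an element of $\fa^kM/(\fa^{k+1}M+\fa^ke)=T(k)$. So a Galois stable line modulo $\fa^k$ has an obstruction class
\[
o_k\in\rH^1(\bQ,T(k)),
\]
whose restriction to a closed subgroup vanishes if and only if this subgroup stabilises a lift.

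\begin{lem}\label{lem:unique}
Let $p=2$ or $p^2\nmid\Delta(f)$. Then $\Gal_{\bQ_p}$ stabilises at most one line modulo each $\fa^k$.
\end{lem}
\begin{proof}
By induction it suffices to see that $\rH^0(\bQ_p,T(k))=0$ for $k\ge0$. For $k=0$ this is the finiteness of the torsion of $J(\bQ_p)$. For $k\geq1$ and $p=2$ it follows from the Hodge--Tate weights. For odd $p$, the eigenvalues of Frobenius on the inertia invariants of $V$ have absolute value $\sqrt p$ or $p$, and so differ from $p^{-k}$.
\end{proof}

\subsection{Local conditions}

\begin{lem}\label{lem:cusp}
Assume that $x_p=\infty$, or that $p$ is odd, $p^2\nmid\Delta(f)$ and $x_p$ reduces to $\infty$ modulo $p$. Then $\Gal_{\bQ_p}$ stabilises a line in $M$.
\end{lem}
\begin{proof}
Let $\chi$ be the $2$-adic cyclotomic character. An element $\gamma\in\pi_1(\cU)$ acts on $\Lambda$ by $\tau\mapsto\tau^{\chi(\gamma)}$. If also $\gamma\omega\gamma^{-1}=\omega^{\chi(\gamma)}$ on $M$, then $\gamma$ preserves the two eigenspaces $M_0$ and $\Lambda e_\infty$ of $\omega$. Since $\pi_1(\cU)$ maps lines to lines, it suffices to show that a conjugate of $s(\Gal_{\bQ_p})$ consists of such elements. This is clear if $x_p=\infty$.

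In the second case, $f$ has at most one double root modulo $p$ and no other multiple root. So $\cX-\cU$ is a divisor with normal crossings at the reduction of $x_p$. Its branches have generic points of characteristic $0$, so $M$ is tame along them. The point $x_p$ factors through the complement of this divisor in the henselisation of $\cX$. By Abhyankar's lemma, \cite{SGA1} XIII \S5, the tame fundamental group of that complement normalises the inertia group of the branch $\infty$ and acts on it by the cyclotomic character.
\end{proof}

\begin{lem}\label{lem:unram}
Assume that $p$ is odd, $p^2\nmid\Delta(f)$ and $x_p$ does not reduce to $\infty$. Then every obstruction class $o_k$ is unramified at $p$.
\end{lem}
\begin{proof}
If $p\nmid\Delta(f)$, then $x_p\in\cU(\bZ_p)$ and inertia acts trivially on $M$.

Let $v_p(\Delta(f))=1$. Then $f$ has valuation $1$ on the residue class of its double root, so $x_p$ does not reduce to the node. Hence $x_p$ meets the divisor $\{\Delta=0\}$ transversally at a smooth point. By Abhyankar's lemma, the image of inertia is topologically generated by an element $\sigma=1+\lambda(-)\,r$ as in Lemma \ref{lem:mono}(3).

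Let $e\in M$ map to $1$ and generate the given line modulo $\fa^k$. Then $\lambda(e)r\in\Lambda e+\fa^kM$. Since $e$ and $r$ are part of a basis, $\lambda(e)\in\fa^k$. So $e-\lambda(e)m$ generates a lift of the line, and it is fixed by $\sigma$.
\end{proof}

\begin{prop}\label{prop:line}
If $x_2=\infty$ and $R_k(f)=0$ for all $k\ge0$, then $\Gal_\bQ$ stabilises a line in $M$.
\end{prop}
\begin{proof}
Suppose we have a stable line modulo $\fa^k$. Let $p=2$, or let $p$ be an odd prime with $p^2\nmid\Delta(f)$ at which $x_p$ reduces to $\infty$. By Lemma \ref{lem:unique} our line is the reduction of the local line of Lemma \ref{lem:cusp}. So $o_k$ vanishes at $p$. Together with Lemma \ref{lem:unram} this gives $o_k\in R_k(f)=0$. Hence the line has a stable lift, and we pass to the limit.
\end{proof}

\section{Reducible sections are cuspidal}\label{sec:red}

Theorem \ref{thm:crit} follows from Lemma \ref{lem:selmer}, Proposition \ref{prop:line} and the next result, whose proof fills this section.

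\begin{thm}\label{thm:red}
Let $s$ be a Selmer section of $\pi_1(U/\bQ)$ with $x_2=\infty$ that stabilises a line in $M$. Then $s$ is cuspidal.
\end{thm}

\subsection{An abelian scheme}
Fix a power $N>8g$ of $2$. Let $E=\bQ(\mu_N)$ and $E_2=E\otimes\bQ_2$, and let $\zeta\in\mu_N$ be the image of $\tau$. Over $U-\{y=0\}$ consider the smooth projective curves
\[
w^N=f(t)^{1+N/2}/(t-x).
\]
Let $A$ be the part of their Jacobian on which $\mu_N$ acts through faithful characters. It is a polarised abelian scheme over a curve over $\bQ$. It has an action of $\bZ[\mu_N]$ that is compatible with the Galois action on this ring, and the Rosati involution induces complex conjugation.

The sheaf $\cG\otimes_\Lambda E_2$ is the Kummer sheaf of this cover. Its local monodromies $-\zeta$, $\zeta^{-1}$, $-\zeta^{-2g}$ at $\theta_i$, $x$, $\infty$ are all nontrivial. Hence, with the right normalisation of the action of $\mu_N$,
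\[
V_2A=M\otimes_\Lambda E_2 .
\]
Choose a neighbourhood of $s$ whose ramification indices above $\infty$ are divisible by $N$, and let $Y$ be its completion. By Lemma \ref{lem:mono} and the criterion of N\'eron--Ogg--Shafarevich, $A$ extends to an abelian scheme over $Y$. Let $y_p\in Y(\bQ_p)$ be the local points of $s$.

For every prime $\ell$ we obtain a representation $W_\ell=s^*V_\ell A$ of $\Gal_\bQ$, with the lattice $s^*T_\ell A$. Its restriction to $\Gal_{\bQ_p}$ is the Tate module of the fibre $A_{y_p}$. For $\iota:E\to\ov\bQ_\ell$ put $W_\iota=W_\ell\otimes_{E\otimes\bQ_\ell,\iota}\ov\bQ_\ell$. This is a Hodge--Tate representation of $\Gal_E$ of dimension $n$.

Since $Y$ is proper, $A_{y_p}$ has good reduction for almost all $p$. For a place $v\mid p$ of $E$, let $P_v\in E[z]$ be the characteristic polynomial over $E$ of the Frobenius endomorphism $\pi_v$ of the reduction. It is the characteristic polynomial of Frobenius on every $W_\iota$ with $\ell\ne p$.

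The stable line gives a character $\psi$ of $\Gal_E$ inside $W_2$, with a quotient $\rho$ of dimension $2g$ over $E_2$. The reduction of $\rho$ is $J[2]$. A Hodge--Tate character comes from an algebraic Hecke character, see \cite{Se1} Ch.~III, and we regard $\psi$ as such by means of a fixed embedding $\ov\bQ\subset\ov E_2$ over $E$.

\subsection{Hodge numbers}

\begin{lem}\label{lem:hodge}
For a suitable embedding $E\subset\bC$, the corresponding eigenspace of the homology of $A$ has Hodge numbers $\{1,2g\}$. After extension of scalars, the Zariski closure of the image of $\Gal_E$ in each $W_\iota$, and also in $\rho$, contains a cocharacter with two weights, one of which has multiplicity $1$.
\end{lem}
\begin{proof}
A local system of rank $1$ on a punctured $\bP^1$ with monodromies $e^{2\pi i\mu_j}$, where $0<\mu_j<1$, has an $\rH^1$ with Hodge numbers $\sum\mu_j-1$ and $\sum(1-\mu_j)-1$. These numbers are also the signature of its intersection form, see \cite{DM} \S2.

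As $N>8g$, there is $a=j/N$ with $j$ odd and $1/n<a<3/(4g)$. Embed $E$ by $-\zeta\mapsto e^{2\pi ia}$. For $A$ the exponents are $a$, taken $n$ times, together with $\frac12-a$ and $\frac32-2ga$. Their sum is $2$, so the Hodge numbers are $\{1,2g\}$.

For $\rho$ we use the prime $2$. The point $y_2$ lies above $\infty$ and thus is algebraic. The stable line is $\Lambda e_\infty$ by Lemma \ref{lem:unique}, so $\rho$ restricts at $2$ to $M_0\otimes E_2$. The inertia generator $\omega$ acts on the geometric fibre $A_{y_2}$ by an automorphism. Its eigenspace $M_0\otimes E_2$ is therefore the Tate module of an abelian subvariety $A_0$. The homology of $A_0$ is spanned by the cycles above the disc $D_0$. With its intersection form, it is thus the faithful part of the homology of the curve $w^N=f(t)^{1+N/2}$. Here the exponents are $a$, taken $n$ times, and $2-na$. So $A_0$ has Hodge numbers $\{1,2g-1\}$ at our embedding.

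The Hodge--Tate cocharacters lie in the algebraic envelope of the Galois image, see \cite{Se2} \S1. For fixed $\iota$ there is one for each $\ell$-adic embedding of the ground field $E$. As this embedding varies, the Hodge numbers of all the eigenspaces occur as multiplicities.
\end{proof}

The following lemma is well known.

\begin{lem}\label{lem:blocks}
Let $G\subseteq\GL(W)$ be an algebraic subgroup acting irreducibly, over an algebraically closed field of characteristic $0$. Assume that $G$ contains a cocharacter as in Lemma \ref{lem:hodge}. Then $W=\bigoplus W^i$, where $G$ permutes the $W^i$ transitively and contains $\prod\SL(W^i)$.
\end{lem}
\begin{proof}
Adding the scalars to $G$ does not change its derived group. So we may assume that the Lie algebra $\fg$ contains an idempotent $\ep=u\otimes u^*$ of rank $1$. The $\fg$-module $W$ is semisimple, and $\ep$ is nonzero on only one simple summand $W^1$. Hence the isotypic components $W^i$, which $G$ permutes transitively, are simple.

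The eigenspaces of ${\rm ad}(\ep)$ on $\fg$ for $-1$ and $1$ have the form $I\otimes u^*$ and $u\otimes I'$, with $I\subseteq W^1\cap\ker u^*$ and $I'\subseteq (W^1)^*\cap u^\perp$. The span of $u$ and $I$ is stable under $\fg$, so $I=W^1\cap\ker u^*$. Dually, $I'$ is as large as possible. Hence $\fg\supseteq\mathfrak{gl}(W^1)$, and the same follows for all $W^i$.
\end{proof}

\begin{lem}\label{lem:big}
The Zariski closure of the image of $\rho$ contains $\SL_{2g}$.
\end{lem}
\begin{proof}
The image of $\Gal_E$ in $S_n$ contains $A_n$, which acts absolutely irreducibly on $J[2]$. So Lemma \ref{lem:blocks} applies to $\rho$. The subgroup that preserves each block is normal of index at most $(n-1)!<\#A_n$. Its image in $S_n$ therefore still contains $A_n$. So it acts irreducibly, and there is only one block.
\end{proof}

\subsection{Splitting at all primes}
We do not know that the $W_\ell$ come from an abelian variety over $\bQ$, so the theorems of Faltings do not apply to them. The next two results take their place.

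\begin{lem}\label{lem:hecke}
Let $\eta$ be an algebraic Hecke character of a finite extension $E'/E$, and let $0<d<2g$. Assume that $\eta(v)$ is an eigenvalue of Frobenius on $\bigwedge^d_{E_2}W_2$ for almost all places $v$ of $E'$. Then $d=1$ and $\eta=\psi|_{E'}$.
\end{lem}
\begin{proof}
Let $G$ be the Zariski closure of the image of $(\rho,\psi,\eta)$ on $\Gal_{E'}$. Taking commutators, we find $\SL_{2g}\times1\times1\subseteq G$. By Chebotarev's theorem the function
\[
\det\big(\eta-\textstyle\bigwedge^d\rho\big)\cdot\det\big(\eta-\psi\bigwedge^{d-1}\rho\big)
\]
vanishes on $G$. So one of its factors vanishes identically on any given coset of $\SL_{2g}$. On such a coset $\eta$ and $\psi$ are constant, whereas $\bigwedge^i\rho$ has no constant eigenvalue for $0<i<2g$. This leaves only $d=1$ and $\eta=\psi$.
\end{proof}

The hypothesis of Lemma \ref{lem:hecke} depends only on the polynomials $P_v$, so it may be checked on any $W_\iota$. It holds for the conjugates of $\psi$ under $\Gal(\ov\bQ/E)$, hence $\psi$ has values in $E$.

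\begin{prop}\label{prop:split}
For every $\ell$ there is a unique $E$-linear, $\Gal_E$-equivariant idempotent $\ep_\ell$ of $W_\ell$ whose image is free of rank $1$ over $E\otimes\bQ_\ell$. It is self-adjoint, and $\Gal_E$ acts on its image through $\psi$.
\end{prop}
\begin{proof}
Suppose that some $W_\iota$ is irreducible. By Lemmas \ref{lem:hodge} and \ref{lem:blocks}, the Zariski closure of the image of $\Gal_E$ on $W_\iota\oplus\psi$ contains $\prod\SL(W^i)\times1$. Since $\psi(v)$ is a root of $P_v$, every element of $\prod\SL(W^i)$ has the eigenvalue $1$. So the blocks have dimension $1$, and over a finite extension $W_\iota$ is a sum of Hodge--Tate characters. The product of two of them contradicts Lemma \ref{lem:hecke}.

Thus $W_\iota$ is reducible. We apply Lemma \ref{lem:hecke} to the determinants of sums of its composition factors. It follows that there are exactly two factors, namely $\psi$ and one of dimension $2g$. In particular $W_\iota$ has a stable line or a stable hyperplane.

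Now we use that $s$ is defined over $\bQ$. Let $\bar\iota$ be the composite of $\iota$ with complex conjugation on $E$. A complex conjugation in $\Gal_\bQ$ normalises $\Gal_E$ and maps $W_\iota$ to $W_{\bar\iota}$. The polarisation identifies $W_{\bar\iota}$ with $W_\iota^*(1)$. Hence $W_\iota$ has a stable line if and only if it has a stable hyperplane. So it has both, and as it has length $2$, it is their direct sum.

The projector onto $\psi$ is the only equivariant idempotent of rank $1$. Therefore it descends to $E\otimes\bQ_\ell$ and equals its adjoint.
\end{proof}

\subsection{Endomorphisms of the local fibres}
Let $\mathscr P$ be the set of places $v\mid p$ of $E$ of degree $1$ and of good reduction for which $\psi(v)$ is a simple root of $P_v$. By Lemma \ref{lem:big}, the function $\det(\psi-\rho)$ does not vanish identically on any component of the Zariski closure of the image of $(\rho,\psi)$. So $\mathscr P$ has density $1$ by Chebotarev's theorem.

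\begin{lem}\label{lem:endo}
There is an integer $b\ge1$ such that for all $v\in\mathscr P$ the abelian variety $A_{y_p}$ over $E_v=\bQ_p$ has an endomorphism $u_v$ that induces $b\ep_\ell$ for all $\ell$.
\end{lem}
\begin{proof}
Write $P_v=(z-\psi(v))Q_v$, and let $\bar A_v$ be the reduction of $A_{y_p}$. The element
\[
\ep(v)=Q_v(\pi_v)/Q_v(\psi(v))\in\End(\bar A_v)\otimes\bQ
\]
induces $\ep_\ell$ for all $\ell\ne p$. One choice of $v$ therefore shows that $\ep_\ell$ preserves $s^*T_\ell A$ for almost all $\ell$. So we can choose $b$ such that $b\ep_\ell$ preserves this lattice for all $\ell$.

Now let $v\in\mathscr P$ be arbitrary. By Tate's full faithfulness theorem, $b\ep_p$ comes from an endomorphism of the $p$-divisible group of $A_{y_p}$ over $\bZ_p$. On the rational Dieudonn\'e module of $\bar A_v$ we obtain an $E$-linear idempotent $\ep_p$ that commutes with $\pi_v$. Its image is the crystalline module of the Hecke character $\psi$ at $v$, on which $\pi_v$ acts by $\psi(v)$. As this root is simple, $\ep_p$ agrees with $\ep(v)$.

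Hence $b\ep(v)$ is integral at all primes, so it is an endomorphism of $\bar A_v$, and it lifts on the $p$-divisible group. By the theorem of Serre--Tate it lifts to $A_{y_p}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:red}]
Consider the $E$-linear, self-adjoint endomorphisms $u$ of the fibres of $A$ that have rank $1$ over $E$ and satisfy $u^2=bu$. Their Rosati norm is fixed, so they are parametrised by a scheme that is finite over $Y_E$. Let $Z\subseteq Y_E$ be its image. By Lemma \ref{lem:endo} we have $y_p\in Z(E_v)$ for all $v\in\mathscr P$.

Suppose that $Z=Y_E$. Over a finite cover of $Y_\bC$, the scheme $A$ then has an abelian subscheme whose homology has dimension $1$ over $E$. Such a subscheme has complex multiplication and finite monodromy. Let $H$ be the complex eigenspace from Lemma \ref{lem:hodge}, viewed as a local system on the $x$-line minus the roots of $f$. We find that a normal subgroup of finite index of the fundamental group has nonzero invariants in $H$. But $H$ is the middle convolution of a local system of rank $1$ with a Kummer sheaf, hence irreducible by \cite{Ka} \S2.9. So $H$ has finite irreducible monodromy, and every nonzero invariant hermitian form on it is definite. This contradicts the signature $\{1,2g\}$.

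Thus $Z$ is finite, and Lemma \ref{lem:support} applies to its image in $X$. Since $x_2=\infty$, the section is cuspidal.
\end{proof}

\section{Application: most curves of odd degree}\label{sec:most}

By Hilbert's irreducibility theorem, the $f$ with Galois group $S_n$ have density $1$ in $\cF_g$, and we continue to consider only these. Means over subsets of $\cF_g$ are upper limits with respect to the height. For a place $v$ of $\bQ$ let $\kappa_v\subseteq\rH^1(\bQ_v,J[2])$ be the image of $J(\bQ_v)$, and let $h_v=\#J(\bQ_v)[2]$. The ratio $\#\kappa_v/h_v$ is $2^g$ for $v=2$, it is $2^{-g}$ for $v=\infty$, and it is $1$ otherwise.

\subsection{All Tate twists at once}
Let $F=\bQ_2(\mu_{2^\infty})$ and
\[
D(f)=\ker\Big(\rH^1(\bQ_2,J[2])\to\rH^1(F,J[2^\infty])\Big).
\]
For a finite set $\Sigma$ of odd primes we put
\[
\Sel_\Sigma(f)=\{c\in\rH^1(\bQ,J[2])\ ;\ c_2\in D(f),\text{ and }c_v\in\kappa_v\text{ for all }v\notin\Sigma\cup\{2\}\}.
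\]
The involution $f\mapsto f^-=-f(-x)$ of $\cF_g$ preserves height and discriminant. It replaces $J$ by its twist by $\bQ(\sqrt{-1})$, so $D(f^-)=D(f)$.

\begin{lem}\label{lem:twists}
Assume that $\Sigma$ contains all odd $p$ with $p^2\mid\Delta(f)$, and that $\Sel_\Sigma(f)$ and $\Sel_\Sigma(f^-)$ vanish. Then $R_k(f)=0$ for all $k\ge0$.
\end{lem}
\begin{proof}
The classes in $\rH^1(\bQ,T(k))$ that are unramified outside $2\Delta(f)\infty$ form a finitely generated $\bZ_2$-module. So a nonzero element of $R_k(f)$ has the form $2^jc$, where $c$ has nonzero image $\bar c\in\rH^1(\bQ,J[2])$.

Let $p\notin\Sigma$ be odd. Then $J$ is semistable at $p$ with trivial component group. Thus $\kappa_p$ is the unramified subgroup, and the first cohomology of inertia with values in $T$ is torsion free. Hence $c$ is unramified at $p$ and $\bar c_p\in\kappa_p$. The same holds for $f^-$.

At $2$ and at $\infty$ the class $c$ is torsion, so there $\bar c$ dies in the cohomology of $J[2^\infty](k)$. At $2$ this gives $\bar c_2\in D(f)$. At $\infty$ it gives the condition $\kappa_\infty$ for $f$ if $k$ is even, and for $f^-$ if $k$ is odd. So $\bar c$ lies in one of the two groups, a contradiction.
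\end{proof}

Let $\nu_p(f)$ be the number of irreducible factors of $f$ modulo $p$, counted with multiplicity. Clearly $h_p\le2^{\nu_p(f)}$.

\begin{lem}\label{lem:D}
We have $\#D(f)\le8^{\nu_2(f)}$, and $D(f)=0$ if $f$ is irreducible over $\bQ_2$. The subspace $D(f)$ is locally constant on the separable monic $f\in\bZ_2[x]$ of degree $n$.
\end{lem}
\begin{proof}
Let $B=J(F)[2^\infty]$. The group $D(f)$ maps to $B/2B$ with kernel inside $\rH^1(\Gal(F/\bQ_2),B[2])$. As $\Gal(F/\bQ_2)$ has two generators, $\#D(f)\le(\#B[2])^3$. The extension $F/\bQ_2$ is totally ramified and pro-$2$, which gives the first two claims.

The kernel of $\rH^1(F,J[2])\to\rH^1(F,J[2^{j+1}])$ increases with $j$ until it reaches $B/2B$, of dimension $\dim B[2]-{\rm corank}\,B$. Each Galois module $J[2^{j+1}]$ is locally constant in $f$. It thus suffices to show that ${\rm corank}\,B=\dim V^{\Gal_F}$ is locally constant.

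The representation $V^{\Gal_F}$ of $\Gal(F/\bQ_2)$ is Hodge--Tate with weights $0$ and $1$. So an open subgroup acts on it by a sum of trivial and cyclotomic characters. The trivial one does not occur, because $J$ has finite torsion over finite extensions of $\bQ_2$. Hence the corank equals $\dim\Hom_{\Gal_{F'}}(\bQ_2(1),V)$ for all large finite $F'\subset F$. By weights, this is the split rank over $F'$ of the torus in the Raynaud uniformisation of $J$. It is therefore also equal to $\dim\Hom_{\Gal_{F'}}(\bQ_3(1),V_3J)$. The representation $V_3J$ of $\Gal_{\bQ_2}$ is locally constant in $f$ by \cite{Kis}.
\end{proof}

\subsection{Review of the count of Bhargava and Gross}
Let $G=\SO_n$ be the split orthogonal group, acting on the space $\mathscr V$ of self-adjoint operators of trace $0$. By \cite{BG}, over a field $K$ of characteristic $0$ the orbits with separable characteristic polynomial $f$ have stabiliser $J[2]$, and they correspond to the kernel of
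\[
\rH^1(K,J[2])\to\rH^1(K,G).
\]
This kernel contains the image of $J(K)$. The spin cover gives a map $q_v:\rH^1(\bQ_v,J[2])\to\rH^2(\bQ_v,\mu_2)=\bZ/2\bZ$, and for finite $v$ the kernel above is the zero set of $q_v$. The commutator pairing on $J[2]$ defined by the spin cover is the Weil pairing. So $q_v$ is a quadratic form whose polar form is the local Tate pairing, see \cite{PR} \S2.

\begin{prop}\label{prop:mass}
Let $S$ be a finite set of primes containing $2$. For $p\in S$ let $\Omega_p\subset\bZ_p^{2g}$ be a compact open set of polynomials with $\Delta\neq0$, and let $C_p(f)\subseteq\rH^1(\bQ_p,J[2])$ be a subset that is locally constant on $\Omega_p$. Assume $C_2\subseteq q_2^{-1}(0)$, and $C_p\subseteq\kappa_p$ for odd $p$. Put $C_v=\kappa_v$ for $v\notin S$. Then, for $f\in\cF_g$ lying in all $\Omega_p$, the mean number of nonzero $c\in\rH^1(\bQ,J[2])$ with $c_v\in C_v(f)$ for all $v$ is at most
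\[
2^{1-g}\prod_{p\in S}\frac1{\vol(\Omega_p)}\int_{\Omega_p}\frac{\#C_p(f)}{h_p(f)}\,df .
\]
\end{prop}
\begin{proof}
This is the upper bound proved in \cite{BG} \S\S10--12 on the way to their Theorems 11.1 and 12.4, except that there $C_2\subseteq\kappa_2$. We recall the argument to show that this restriction is not needed.

By Hasse--Minkowski, each class in question gives a $G(\bQ)$-orbit, which is irreducible in the sense of \cite{BG} because $c\neq0$. Such an orbit meets $\mathscr V(\bZ)$ if it meets every $\mathscr V(\bZ_p)$ locally. For odd $p$ this holds for all classes in $\kappa_p$ by \cite{BG}. At $2$, the characteristic polynomial is a smooth map where $\Delta\ne0$, and $\Omega_2$ is compact. So the orbits in all the $C_2(f)$ have representatives in one compact subset of $\mathscr V(\bQ_2)$. Multiplication by a fixed power $4^j$ makes them integral. It replaces $f$ by $4^{jn}f(x/4^j)$, which defines the same curve and multiplies the height by $4^j$. So we may assume that all the orbits are integral.

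Integrality is the only property of $C_2$ that the count uses. The number of irreducible integral orbits with congruence weights is given asymptotically by a volume, \cite{BG} \S10. Take the weights that count each admissible rational orbit once. By the change of variables in \cite{BG} \S12, the prime $p$ contributes $\vol(G(\bZ_p))\int\#C_p/h_p\,df$, up to the absolute value of a rational constant, and similarly at $\infty$. The constants cancel by the product formula, and the group volumes multiply to the Tamagawa number $2$. The real place leaves the factor $2^{-g}$, and the primes outside $S$ leave the factor $1$.
\end{proof}

\subsection{Chabauty's method for sections}
We identify $J(\bQ_2)$ modulo torsion with $\bZ_2^g$. Every non-torsion point of $X(\bQ_2)\subset J(\bQ_2)$ is then a multiple of a primitive vector. Let $\Xi(f)\subset\bF_2^g$ be the set of reductions of these vectors. We use the following local results of Poonen and Stoll, who write $\rho\log(X(\bQ_2))$ for $\Xi(f)$. They allow a term $c_1x^{n-1}$, which can be removed over $\bZ_2$ since $n$ is odd.
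\begin{itemize}
\item[(i)] Outside a closed set of measure $0$ of $2$-adic polynomials, the only torsion points in $X(\bQ_2)$ are Weierstra\ss\ points, and $\Xi(f)$ is locally constant, see \cite{PS} \S8, in particular Prop.~8.7.
\item[(ii)] The mean of $\#\Xi(f)$ is at most $6g+9$, see \cite{PS} Cor.~9.10.
\item[(iii)] The curve $y^2+y=x^n+x+1$ lies outside the exceptional set of (i) and has $\#\Xi=1$, see \cite{PS} \S10.
\end{itemize}
We say that $f$ satisfies \textbf{condition (C)} if no nonzero element of the $2$-Selmer group of $J$ maps into $\Xi(f)\cup\{0\}\subset\bF_2^g$, and $X(\bQ_2)$ has no point of odd order other than $\infty$. By (i), (ii) and Proposition \ref{prop:mass}, condition (C) fails on a set of upper density at most
\begin{equation}\label{eq:PS}
2^{1-g}(6g+10).
\end{equation}
The next lemma carries \cite{PS} Prop.~6.2 over to sections.

\begin{lem}\label{lem:chab}
If $f$ satisfies {\rm (C)}, then every Selmer section of $\pi_1(U/\bQ)$ or $\pi_1(X/\bQ)$ has $x_2=\infty$.
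\end{lem}
\begin{proof}
The difference between the section and $s_\infty$ defines a class $\delta\in\rH^1(\bQ,T)$ that localises to the Kummer classes of the $x_p-\infty$. So $\delta$ lies in the compact Selmer group, which is finitely generated and saturated in $\rH^1(\bQ,T)$.

Suppose that $\delta\ne0$. Then $\delta=2^j\delta'$, where $\delta'$ lies in this group and reduces to a nonzero element of the $2$-Selmer group. We have $x_2=2^j\delta'_2$ in $\bZ_2^g$. So the image of $\delta'$ in $\bF_2^g$ is zero or lies in $\Xi(f)$, contrary to (C). Hence $\delta=0$. Then $x_2$ has odd order, so $x_2=\infty$.
\end{proof}

\subsection{Duality}
Proposition \ref{prop:mass} does not apply to $\Sel_\Sigma(f)$ itself, since its elements need not give orbits. It does apply to the dual Selmer group.

\begin{prop}\label{prop:dual}
Let $S=\Sigma\cup\{2\}$. The set of $f\in\cF_g$ with $\sum_{p\in S}\nu_p(f)\le g/6$ and $\Sel_\Sigma(f)\ne0$ has upper density at most $2^{1-g/2}$.
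\end{prop}
\begin{proof}
By Lemma \ref{lem:D} we may work in a product of compact open sets $\Omega_p$, for $p\in S$, on which $J[2]$, $\nu_p$, $q_2$ and $D=D(f)$ are constant. Indeed, finitely many disjoint sets of this kind cover all but an arbitrarily small measure.

The dual group $\Sel^*_\Sigma(f)$ is defined by the conditions $D^\perp$ at $2$, zero at $p\in\Sigma$, and $\kappa_v$ elsewhere. The group $\rH^1(\bQ_p,J[2])$ has order $h_p^2$ for odd $p$ and $4^gh_2^2$ for $p=2$. The formula of Greenberg and Wiles, \cite{NSW} 8.7.9, and Lemma \ref{lem:D} give
\[
\frac{\#\Sel_\Sigma(f)}{\#\Sel_\Sigma^*(f)}=\mu,\qquad\text{where}\qquad \mu=2^{-g}\,\frac{\#D}{h_2}\prod_{p\in\Sigma}h_p\le2^{-g/2}.
\]
A class $c\in\Sel^*_\Sigma(f)$ has $q_v(c)=0$ for all $v\neq2$, hence $q_2(c)=0$ by reciprocity in the Brauer group. Let $\vartheta$ be the proportion of zeros of $q_2$ on $D^\perp$. By Proposition \ref{prop:mass}, the mean of $\#\Sel^*_\Sigma(f)-1$ is at most
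\[
2^{1-g}\cdot\frac{\vartheta\cdot\#D^\perp}{h_2}\prod_{p\in\Sigma}\frac1{h_p}=\frac{2\vartheta}\mu .
\]
So the mean of $\#\Sel_\Sigma(f)-1$ is at most $\mu+2\vartheta-1$.

The radical of the Tate pairing on $D^\perp$ is contained in $D$. Squaring the Gau\ss\ sum of $q_2$ on $D^\perp$ therefore yields
\[
|2\vartheta-1|\le\big(\#D/\#D^\perp\big)^{1/2}=2^{-g}\,\#D/h_2\le\mu .
\]
Hence $\Sel_\Sigma(f)\ne0$ holds with relative upper density at most $2\mu$.
\end{proof}

\subsection{The densities}

\begin{lem}\label{lem:sieve}
\begin{enumerate}
\item The mean of $\nu_p$ is at most $3+2\log n$.
\item For odd $p$, the condition $p^2\mid\Delta(f)$ has density at most $4/p^2$.
\item For an integer $L\ge2$, the $f$ with $p^2\mid\Delta(f)$ for some $p>L$ have upper density at most $4/L$.
\end{enumerate}
\end{lem}
\begin{proof}
The reduction $\bar f$ is equidistributed modulo any monic polynomial of degree less than $n$.

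(1) We count the prime powers that divide $\bar f$. At most one has degree $n$, and there are at most $p^d/d$ primes of degree $d$. So the mean is at most $1+\sum_{d<n}2/d$.

(2) The probability that $\bar f$ is divisible by the square of a polynomial of degree at least $2$ is at most $\sum_{d\ge2}p^{-d}\le2p^{-2}$. The probability of a triple root in $\bF_p$ is at most $p^{-2}$. Otherwise $p^2\mid\Delta(f)$ requires some $a\in\{1,\dots,p\}$ with $p\mid f'(a)$ and $p^2\mid f(a)$, which has probability at most $p^{-2}$.

(3) By (2) it suffices to know that this upper density tends to $0$ as $L\to\infty$. For the set of all monic polynomials of degree $n$, with the same height, this follows from the tail estimate of Bhargava, Shankar and Wang \cite{BSW}. It passes to $\cF_g$ through the injection $(f,a)\mapsto f(x+a)$. If $|a|$ and the height of $f$ are at most $H$, then $f(x+a)$ has height $O_n(H)$ and the same discriminant.
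\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemmas \ref{lem:selmer} and \ref{lem:chab} and Theorem \ref{thm:crit}, it suffices that $f$ satisfies (C) and the hypotheses of Lemma \ref{lem:twists} for some $\Sigma$.

For large $g$, let $\Sigma$ be the set of odd primes up to $L=\lceil\sqrt g\,\rceil$. We use (\ref{eq:PS}), Lemma \ref{lem:sieve}(3), Markov's inequality with Lemma \ref{lem:sieve}(1), and Proposition \ref{prop:dual} for $f$ and $f^-$. The excluded polynomials have upper density at most
\[
2^{1-g}(6g+10)+\frac4L+\frac{6L(3+2\log n)}g+2^{2-g/2}=O(g^{-1/2}\log g).
\]

Now let $g\ge3$ be arbitrary, and take $\Sigma=\emptyset$. The curve in (iii) belongs to
\[
f_0=x^n+4^{n-1}x+5\cdot4^{n-1},
\]
which is irreducible over $\bQ_2$ by its Newton polygon. On a small neighbourhood $\Omega_2$ of $f_0$ we thus have $D(f)=0$ and $\#\Xi(f)=1$. Consider the $f\in\cF_g\cap\Omega_2$ with $p^2\nmid\Delta(f)$ for all odd $p\le L$. By Lemma \ref{lem:sieve}(2) their density is at least a constant $d_0>0$ that does not depend on $L$.

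By Proposition \ref{prop:mass}, condition (C) fails for a proportion at most $2^{2-g}$ of them, and $\Sel_\emptyset(f^-)\ne0$ holds for a proportion at most $2^{1-g}$. Condition (C) implies $\Sel_\emptyset(f)=0$, as $D(f)=0$. Since $6\cdot2^{-g}\le\frac34$, Lemma \ref{lem:sieve}(3) leaves a set of lower density at least $d_0/4-4/L$. This is positive for large $L$.
\end{proof}

\begin{cor}
Let $f$ belong to the set of Theorem \ref{thm:main}. Then Conjecture \ref{conj:SC} holds for every smooth, geometrically connected curve over $\bQ$ with a nonconstant morphism to $U_f$.
\end{cor}
\begin{proof}
The local points of a section lie above $\infty$, so Lemma \ref{lem:support} applies.
\end{proof}

\section{Beyond the affine curve}\label{sec:proj}

For the polynomials found above, Lemma \ref{lem:chab} shows that every section for the projective curve $X_f$ also has $x_2=\infty$. Such a section equals $s_\infty$ if it lifts to $U_f$, but we cannot prove that it lifts.

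Our local system does not descend to $X_f$. By Lemma \ref{lem:mono}(4), the monodromy of a specialisation at $\infty$ is scalar only if $\tau^{2n}=1$, that is, for $\tau=\pm1$. Other quotients of $\pi_1(X_f)$ lead to Galois modules such as $\bigwedge^2J[2]$, for whose Selmer groups we know no analogue of Proposition \ref{prop:mass}. So the following question remains.

\begin{ques}
Is $s_\infty$ the only section of $\pi_1(X_f/\bQ)$ for a positive proportion of $f\in\cF_g$?
\end{ques}

\end{document}
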